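# Absence of Ordering in the Large $N$ Pyrochlore and Kagome Antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the classical nearest neighbour $O(N)$ antiferromagnet on the pyrochlore and kagome lattices. For every $N$ above a threshold which does not depend on the temperature, we prove that it is a spin liquid at all temperatures. The free energy is analytic, no local observable has long range order, and the spin correlations decay exponentially. The structure factor agrees with its $N=\infty$ value up to a factor $1+O(1/N)$, uniformly in temperature and momentum, and therefore has pinch points at zero temperature. The proof is an induction on the volume based on Harnack's inequality.

## 1 Introduction

The subject of this paper is the low temperature behaviour of the antiferromagnet with Hamiltonian

$$H=\frac12\sum_v\Big|\sum_{x\in v}S_x\Big|^2=\sum_{x\sim y}S_x\cdot S_y+\text{const},\qquad S_x\in\mathbb R^N,\quad |S_x|^2=N. \tag{1}$$

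Here $v$ runs over the corner-sharing tetrahedra of the pyrochlore lattice ($d=3$) or the triangles of the kagome lattice ($d=2$). The Gibbs weight is $e^{-\beta H}$. We write $(BS)_v$ for the inner sum. The ground states are the solutions of $BS=0$, and they have an extensive number of degrees of freedom. The question is whether thermal fluctuations select an ordered subset of them.

Villain [1] proposed that the pyrochlore magnet stays disordered down to zero temperature, and simulations support this [2,3]. Moessner and Chalker [3] predicted from a counting of constraints that selection occurs only for small $N$: for $N=2$ on the pyrochlore lattice and for $N\le3$ on the kagome lattice. Garanin and Canals [4] solved the case $N=\infty$. There the covariance of one spin component is

$$G=(\lambda+\beta B^tB)^{-1},\qquad \lambda\text{ fixed by }G_{xx}=1. \tag{2}$$

As $\beta\to\infty$ it tends to a multiple of the projection onto $\ker B$. This projection decays like a dipole field, and its symbol has a discontinuity known as a pinch point. Isakov, Gregor, Moessner and Sondhi [5] argued that this form survives to all orders in $1/N$. The resulting Coulomb phase is reviewed in [6]. These arguments do not exclude a transition at very low temperature, and for the kagome lattice with $N=3$ such a transition has recently been proposed [7]. We know of no earlier proof that it is absent for any finite $N\ge2$.

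We prove that it is absent for all $N\ge N_0$. The free energy and all local expectations are analytic for $0\le\beta<\infty$. The structure factor of every local polynomial observable is bounded uniformly in momentum and in $\beta$, which excludes magnetic, nematic, chiral and bond order alike. The spin covariance $\Gamma$ decays exponentially on the scale $\sqrt{1+\beta}$ and satisfies

$$(1-C/N)\,G\le\Gamma\le(1+C/N)\,G \tag{3}$$

as a quadratic form. The precise statement is the Theorem in Sect. 4.3. Our $N_0$ is large, and the pyrochlore case $N=3$ remains open.

After the constraint has been expressed through an auxiliary field, the weight is a complex determinant raised to the power $-N/2$. For fixed $\beta$ and $N\ge N_0(\beta)$ one would expect a cluster expansion to converge. But $\sum_y|G_{xy}|$ diverges as $\beta\to\infty$, so such an expansion is not uniform in temperature. Covariances of this kind are usually treated by the renormalization group [8].

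We instead integrate the auxiliary field one site at a time and propagate a positivity property: a holomorphic function with positive real part has an expectation with positive real part. Harnack's inequality lets this property pass through each step without loss, so errors do not accumulate with the volume. Only the decay of $G_{xy}^2$ is needed. A second difficulty is that very large auxiliary fields block the flux and may resonate with one another over long distances. This is dealt with by an integrality argument in Lemma 3.

Sect. 2 contains the definitions and the properties of the determinant. In Sect. 3 we bound the effect of fixing the field at small or at large values. Sect. 4 carries out the induction and derives the results on the correlations.

We end with the closest rigorous work, which concerns ferromagnets. Kupiainen [9] proved a mass gap at large $N$ above the critical temperature of the spherical model. Kopper [10] and Ito and Tamura [11] analysed the auxiliary field integral by small/large field cluster expansions. In two dimensions all three require $N$ to grow exponentially with $\beta$. Exponential decay at all temperatures has now been proved for the planar ferromagnet with $N\ge3$ [12,13]. Those results concern nonnegative couplings in $d=2$.

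We use the auxiliary field representation of [9–11]. From [10] we take the device of surrounding a large field by a corridor whose width grows with the field. Induction on the volume as a way to show that a partition function does not vanish is familiar from Dobrushin and Barvinok [14]. The representation of complex weights by positive measures on a complexified space appears in [15], and the use of operator norms in place of kernel decay appears in [16].

## 2 Definition of the Model and Properties of the Determinant

**Lattice.** Let $d\in\{2,3\}$. The graph $\mathbb G$ has as vertices the $n\in(\mathbb Z/L)^{d+1}$ with coordinate sum $0$ or $1$. A vertex $n$ of sum $0$ is joined to $n+e_0,\dots,n+e_d$. This is the honeycomb or the diamond lattice on a torus. Its edges are our sites, and their set is $\Lambda$. Two sites are neighbours if they share a vertex, and $|x-y|$ is the resulting graph distance. The matrix $B$ is the unsigned incidence matrix of $\mathbb G$.

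Since $\mathbb G$ is bipartite, every cycle defines a vector in $\ker B$ with alternating entries $\pm1$. We use three elementary facts.

**G1:** The automorphisms of $\mathbb G$ act transitively on $\Lambda$.

**G2:** Every site $y$ is the only common site of two hexagons $h_y,h'_y$.

**G3:** $\ker B$ is spanned by the hexagons and $d$ zigzag cycles winding around the torus. Each of the zigzags may be chosen among $L^{d-1}$ disjoint translates.

To see G3, contract the edges of direction $e_0$. This gives the cubic torus, and the hexagons in the directions $e_0,e_i,e_j$ become its plaquettes.

**Notation.** We assume throughout that $N$ is large and

$$L\ge N+d\log(1+\beta). \tag{4}$$

Positive constants $c,C$ depend only on $d$. A large constant $M$ will be fixed in terms of them, and $N_0$ in terms of $M$. Constants written $O(1)$ may depend on $M$, but not on $N,\beta,L$. The dot product is bilinear, the real part of a matrix is its Hermitian part, and a function on $\Lambda$ also denotes the corresponding diagonal matrix. A matrix has range $r$ if its entries vanish for $|x-y|>r$.

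Define $\lambda$ and $G$ by (2), which is possible by G1, and put $Q=G^{-1}$. Since $\dim\ker B\ge|\Lambda|/3$, we have $1/3\le\lambda\le1$. Let

$$\Omega=\{z\in\mathbb C^\Lambda:\operatorname{Im}z_y<1/6\ \text{ for all }y\},\qquad G(z)=(Q+iz)^{-1},\qquad K_z=G^{1/2}zG^{1/2}.$$

On $\Omega$ we have $\operatorname{Re}(1+iK_z)\ge1/2$ and $\|G(z)\|\le6$. The action

$$\Phi(z)=-\frac N2\log\det(1+iK_z)+\frac{iN}2\sum_yz_y,\qquad \frac{\partial\Phi}{\partial z_y}=-\frac{iN}2\big(G(z)_{yy}-1\big), \tag{5}$$

is holomorphic there. For real $\zeta$ put $\ell(\zeta)=\sum_y\log(1+\zeta_y^2)$.

**Lemma 1:** Let $\zeta$ be real. Take a subspace of $\mathbb R^\Lambda$ containing all hexagons which meet $\operatorname{supp}\zeta$, with the scalar product $u\cdot Qv$. Let $K$ be the operator which represents the form $u\cdot\zeta v$ on it. Then
$$\log|\det(1+iK)|\ge c\,\ell(\zeta).$$
In particular $\operatorname{Re}\Phi(\zeta)\le-cN\ell(\zeta)$, and the matrix $(G_{xy}^2)$ is bounded below by $c$ as an operator.

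*Proof:* Divide $\operatorname{supp}\zeta$ into at most $C$ classes, within each of which the sets $h_y\cup h'_y$ are disjoint. We have $Qh_y=\lambda h_y$. So for $y$ in one class the vectors $h_y/\sqrt{6\lambda}$ are orthonormal, and so are the $h'_y/\sqrt{6\lambda}$. Between these two systems $K$ is diagonal, with entries $\pm\zeta_y/6\lambda$. Compression decreases singular values, so $\operatorname{tr}\log(1+K^2)$ is at least the sum of $\log(1+\zeta_y^2/36)$ over the class. Now average over the classes. The last claim follows by letting $\zeta\to0$. ∎

**Sources.** Let $J$ be a complex symmetric matrix on $\mathbb C^\Lambda\otimes\mathbb C^N$ with

$$\|G^{1/2}JG^{1/2}\|\le N^{-2}. \tag{6}$$

Put $V(z)=-\frac12\int_0^1\operatorname{tr}J(Q+iz+tJ)^{-1}dt$. Changing one $z_y$ changes the inverse by a matrix of rank at most $N$. Hence on $\Omega$

$$|\partial V/\partial z_y|\le C/N,\qquad |V(z)-V(z')|\le (C/N)\,\#\{y:z_y\ne z'_y\}. \tag{7}$$

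For a polynomial $F(S)$, let $\hat F(z)$ be its expectation by Wick's rule with covariance $(Q+iz+J)^{-1}$. Then

$$\int F(S)\,e^{-\beta H-\frac12S\cdot JS}\prod_x\delta(|S_x|^2-N)\,dS=\text{const}\int_{\mathbb R^\Lambda}\hat F(z)\,e^{\Phi(z)+V(z)}dz, \tag{8}$$

with a positive constant independent of $F$ and $J$. This is Fourier inversion in the variables $|S_x|^2$, which is justified by Lemma 1.

We next show that the action is almost local, whatever the distant fields are. Put $R=N^{2/(3d)}$.

**Lemma 2:** There is a symmetric, translation invariant matrix $\Pi$ with nonnegative entries and range $R/2$ such that

$$c\le\Pi\le C\ \text{ as an operator},\qquad \sum_{f:\,|f-y|\ge r}\Pi_{yf}\le C(1+r)^{-d}. \tag{9}$$

These bounds also hold for the same kernel on the infinite lattice. With $E_y(z)=N^{-2/3}+\sum_f\Pi_{yf}|z_f|^2$, the following hold for all $z\in\Omega$.

a) $|G(z)_{yy}-1+i(\Pi z)_y|\le CE_y(z)$.

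b) If $\zeta$ is real, $\|\zeta\|_\infty\le s$, $s\ge1$ and $0\le t\le1$, then
$$\big|\zeta\cdot\big(\nabla\Phi(z+t\zeta)-\nabla\Phi(z)-\nabla\Phi(t\zeta)\big)\big|\le CsN^{4/3}\sum_y\zeta_y^2E_y(z).$$

*Proof:* Let $\gamma(q)=1+\sum_{j=1}^de^{iq_j}$ for $q\in[-\pi,\pi]^d$. The symbol of $BB^t$ is the $2\times2$ matrix with diagonal entries $d+1$ and off-diagonal entries $\gamma,\bar\gamma$. Consider the scalar Fourier multiplier

$$D(q)=1-\frac{\beta^2|\gamma(q)|^2}{(\lambda+\beta(d+1))^2},\qquad c|q|^2\le D(q)\le1.$$

It is proportional to the determinant of the symbol of $\lambda+\beta BB^t$. Since $\lambda G=1-\beta B^t(\lambda+\beta BB^t)^{-1}B$, the matrix $GD$ has range $C$.

Define the polynomial $p_n$ by $p_n(\sin^2\vartheta)=(\sin n\vartheta/n\sin\vartheta)^2$. It has degree less than $n$, and $p_n(0)=1$. On $[0,1]$ it satisfies $|p_n(t)|\le\min(1,1/n^2t)$. Put

$$\varphi_y=p_n(D)\delta_y,\qquad u_y=G(\delta_y-\varphi_y).$$

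Then $u_y$ is supported within distance $Cn$ of $y$. By Plancherel, $\|\varphi_y\|^2\le Cn^{-d}$ for $n\le L$. Varying $n$, we find $\sum_{|f-y|\ge r}G_{yf}^2\le C(1+r)^{-d}$.

Now fix $n=\lfloor cR\rfloor$ so that $u_y$ is supported within $R/2$ of $y$, and set $\Pi_{yf}=u_y(f)^2$. Since $\|u_y-G\delta_y\|^2\le CR^{-d}$, the last estimate and Lemma 1 give (9). The same reasoning applies on the infinite lattice with the same $\lambda$.

With $r_y=\varphi_y-izu_y$ we have $G(z)\delta_y=u_y+G(z)r_y$. Using this twice and subtracting the case $z=0$, we obtain for $\Delta=G(z)-G$

$$\Delta_{yy'}=-i\,u_y\cdot zu_{y'}+r_y\cdot G(z)r_{y'}-\varphi_y\cdot G\varphi_{y'}. \tag{10}$$

Since $R^{-d}=N^{-2/3}$, we have $\|r_y\|^2\le CE_y$, and a) follows.

A matrix with entries $a_y\cdot Ua_{y'}$ has trace norm at most $\|U\|\sum_y\|a_y\|^2$. Moreover $\sum_f\Pi_{yf}|z_f|\le CE_y^{1/2}\le CN^{1/3}E_y$. So (10) bounds the trace norm of $\zeta\Delta\zeta$ by $CN^{1/3}\sum_y\zeta_y^2E_y$. The resolvent identity gives

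$$G(z+t\zeta)-G(t\zeta)=\big(1-itG(z+t\zeta)\zeta\big)\,\Delta\,\big(1-it\zeta G(t\zeta)\big).$$

Subtract $\Delta$, multiply by $\zeta$ and take the trace. Each of the three remaining terms is the trace of $\zeta\Delta\zeta$ times a matrix of norm at most $Cs$. By (5) this proves b). ∎

The bound b) is useless for very large fields. For those we have the following estimate, which puts no restriction on $z$ outside a thin neighbourhood.

**Lemma 3:** Let $\zeta$ be real and supported in $Y\subset\Lambda$, and let $Y^+$ be the union of the hexagons meeting $Y$. If $z\in\Omega$ and $|z_y|\le2s$ on $Y^+$, where $s\ge2$, then
$$\operatorname{Re}\big(\Phi(z+\zeta)-\Phi(z)\big)\le-cN\ell(\zeta)+CN|Y|\log s.$$

*Proof:* Replacing one $z_y$, $y\in Y^+$, by zero is a perturbation of rank one. It changes the modulus of each of the two determinants by a factor between $(1+12s)^{-1}$ and $1+12s$. So we may assume $z=0$ on $Y^+$.

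Give $\mathbb R^\Lambda$ the scalar product $u\cdot Qv$. Let $\mathcal H_1$ consist of the vectors supported in $Y^+$, and let $\mathcal H_2$ be its orthogonal complement. The form $Q+iz$ is represented by $1\oplus W$, with $\operatorname{Re}W\ge1/2$. Let $K_{jk}$ be the blocks of the form $\zeta$, and let $\pi_j:\mathcal H_j\to\mathbb R^Y$ be the restriction maps. Then $G'=\pi_1\pi_1^t$ is invertible, and $G'+\pi_2\pi_2^t=G_Y$ is the restriction of $G$ to $Y$.

Put $U=-\pi_1^tG'^{-1}\pi_2$. For $v\in\mathcal H_2$ the vector $v+Uv$ vanishes on $Y$. Hence $K_{12}=-K_{11}U$ and $K_{22}=U^tK_{11}U$, and Schur's formula gives

$$\frac{\det(Q+iz+i\zeta)}{\det(Q+iz)}=\det(1+iK_{11})\,\frac{\det(W+\Sigma)}{\det W},\qquad \Sigma=U^t\frac{iK_{11}}{1+iK_{11}}U.$$

Lemma 1 applies to the first factor. Since $\operatorname{Re}\Sigma\ge0$, we have $\|(W+\Sigma)^{-1}\|\le2$. The singular value inequalities of Weyl and Horn [17] then give

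$$\Big|\frac{\det W}{\det(W+\Sigma)}\Big|=\big|\det\big(1-\Sigma(W+\Sigma)^{-1}\big)\big|\le\det(1+U^tU)^2=\Big(\frac{\det G_Y}{\det G'}\Big)^2.$$

It remains to show that

$$\det G_Y\le C^{|Y|}\det G'. \tag{11}$$

For $u\in\mathbb R^Y$ we have $u\cdot G'u=\sup_{v\in\mathcal H_1}(2u\cdot v-v\cdot Qv)$. Take for $v$ a multiple of $u$, and then a multiple of $\sum_h(h\cdot u)h$, where $h$ runs over the hexagons. This gives $G'\ge c\big((1+\beta)^{-1}+I\big)$, where $I$ is the integer matrix with $u\cdot Iu=\sum_h(h\cdot u)^2$. The product of the nonzero eigenvalues of $I$ is a positive integer. Therefore

$$\det G'\ge c^{|Y|}(1+\beta)^{-k},\qquad k=\dim\ker I.$$

Let $V_0,\dots,V_m$ be the components of $\mathbb G$ after the edges in $Y$ have been deleted, with $V_0$ the largest. For $1\le j\le m$ let $u_j=B^t\chi_j$, where $\chi_j$ is the indicator of $V_j$ times the sublattice sign. These integer vectors form a basis of $\mathbb R^Y\cap(\ker B)^\perp$, so their Gram determinant is at least one. Moreover $u_j\cdot Gu_j\le C|V_j|/(1+\beta)$. By the inequalities of Fischer and Hadamard,

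$$\det G_Y\le C^{|Y|}(1+\beta)^{-m}\prod_{j=1}^m|V_j|.$$

The isoperimetric inequality gives $|V_j|\le C|\partial V_j|^2$, and $\sum_j|\partial V_j|\le2|Y|$. So the last product is at most $C^{|Y|}$.

By G3 we have $k\le m+d$. If $|Y|<L$, the zigzags can be chosen to avoid $Y$, and $k=m$. If $|Y|\ge L$, then $(1+\beta)^d\le e^{|Y|}$ by (4). In both cases (11) follows. ∎

Finally we make the quadratic part of the action almost diagonal. Both the transformation and its inverse must have finite range, since otherwise one very large field would spread over too many sites. Put $\omega(x,y)=(1+|x-y|)^{d/2}$. Let $\|K\|_\omega$ be the largest row or column sum of $|K_{xy}|\,\omega(x,y)$. This norm is submultiplicative. For real $w$ put

$$g(w)=N^{3/4}\sum_y\log(1+N^{-3/4}w_y^2).$$

**Lemma 4:** There is a real invertible matrix $T$ such that $T$ and $T^{-1}$ have range $R_0=O(1)$, and

$$\|T^{\pm1}\|_\omega\le C,\qquad \|\Theta\|_\omega\le M^{-4}\quad\text{for }\ \Theta=1-\tfrac12T^t\Pi T. \tag{12}$$

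With $z(w)=N^{-1/2}Tw$, we have $g(w)\le CN\ell(z(w))$ for real $w$.

*Proof:* The translation invariant kernels on the infinite lattice with finite norm $\|\cdot\|_\omega$ form a Banach algebra. By the weighted Wiener lemma [18], the spectrum of an element is its spectrum on $\ell^2$. The symmetric kernels with nonnegative entries which satisfy (9) form a compact subset. So $\Xi=-\frac12\log(\Pi/2)$ lies in a fixed compact set as well.

Given an accuracy, we can therefore truncate $\Xi$ at a range which depends only on that accuracy. We transfer the result to the torus by periodization, which is a contractive homomorphism. By edge colouring, the truncated matrix is a sum of boundedly many real symmetric matrices $\Xi_j$, each of them diagonal or supported on a matching. The matrices $e^{\pm\Xi_j/n}$ have finite range. By the Lie product formula, $T=(\prod_je^{\Xi_j/n})^n$ satisfies (12) for a suitable accuracy and some $n=O(1)$.

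For the last claim, split $\zeta=z(w)$ into its parts with $|\zeta_y|\le1$ and $|\zeta_y|>1$. Let $w=w^1+w^2$ be the corresponding splitting. Then $g(w)\le2g(w^1)+2g(w^2)$ and $g(w^1)\le\|w^1\|^2\le CN\ell(\zeta)$. For large $N$ also
$$g(w^2)\le O(1)N^{3/4}\sum_{|\zeta_y|>1}\log(1+CN\zeta_y^2)\le N\ell(\zeta).\qquad∎$$

## 3 Frozen Fields: Small and Large Field Bounds

We now work in the variables $w$, on the domain $\mathcal W=\{w:z(w)\in\Omega\}$. We write $\Psi(w)=\Phi(z(w))$, and regard $V$ and $E_y$ as functions of $w$. A *test function* is a holomorphic function on $\mathcal W$ of at most quadratic growth. For $A\subset\Lambda$ and $b\in\mathcal W$ define

$$Z(A,b)\,\langle F\rangle_{A,b}=\int_{\mathbb R^A}\big(Fe^{\Psi+V}\big)(b+w)\prod_{y\in A}\frac{dw_y}{\sqrt{2\pi}},\qquad\langle1\rangle_{A,b}=1. \tag{13}$$

Thus the sites in $A$ are integrated and the others are frozen. The shift by $b$ changes the modulus of the determinant by a factor which is bounded above and below, locally uniformly in $b$. So by Lemmas 1 and 4 the integral converges and is holomorphic in $b$.

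Let $C_0$ be a bound for $\sum_x(1+|x-f|)^{-d-1}$. For a function $F$ on $\mathcal W$ put

$$\|F\|_b=\inf\Big\{\alpha+C_0M^2\sum_fa_f:\ \alpha,a_f\ge0,\ \ |F(w)|\le\alpha+\sum_fa_f|w_f-b_f|^2\text{ on }\mathcal W\Big\}.$$

This is subadditive and monotone in $|F|$, and it is at most $\sup|F|$.

**Definition:** A point $b\in\mathcal W$ is *admissible* for $A$ if

$$|b_y|\le M\operatorname{dist}(y,A)^{d/2}\qquad\text{whenever }\operatorname{dist}(y,A)\le R. \tag{14}$$

The set $A$ is *regular* if, for every admissible $b$ and every test function $F$,

$$Z(A,b)\ne0,\qquad|\langle F\rangle_{A,b}|\le\|F\|_b. \tag{15}$$

An admissible $b$ vanishes on $A$ and is admissible for all subsets of $A$. Within distance $3R_0$ of $A$ it satisfies $|z(b)_y|\le O(1)N^{-1/2}$. Our aim is to show that every set is regular.

**Lemma 5:** Suppose that $|b_f|\le M\omega(x,f)$ for $|f-x|\le R$. Then:

a) $\|E_y\|_b\le O(1)N^{-2/3}$ for $|y-x|\le3R_0$.

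b) $\|w_x+\partial_x\Psi\|_b\le1/(2M)$, and $\|w_y+\partial_y\Psi\|_b\le O(1)$ for $|y-x|\le2R_0$.

*Proof:* Let $|T|$ have the entries $|T_{xy}|$. By the Schwarz inequality,
$$E_y\le N^{-2/3}+CN^{-1}\sum_f(\Pi|T|)_{yf}|w_f|^2.$$
Only sites with $|f-x|\le R$ occur, and for them $|b_f|^2\le O(1)N^{1/3}\omega(y,f)$. Since $\|\Pi|T|\|_\omega\le C$, this gives a).

By (5) and Lemma 2a),
$$|w_y+\partial_y\Psi-(\Theta w)_y|\le C\sqrt N\sum_f|T_{fy}|E_f.$$
Also $\|w_f\|_b\le CM^2\omega(x,f)$ for $|f-x|\le R$. Hence
$$\|w_y+\partial_y\Psi\|_b\le CM^{-2}\omega(x,y)+O(1)N^{-1/6},$$
which gives b). ∎

For the rest of this section fix a set $A$, a point $b$ admissible for $A$, and a site $x\in A$.

**Proposition 6:** For complex $|t|<M$, the point $b+t\delta_x$ is admissible for $A\setminus x$. If $A\setminus x$ is regular, then
$$Z(A\setminus x,b+t\delta_x)=Z(A\setminus x,b)\,e^{-t^2/2+u(t)},\qquad|u(t)|\le|t|/M.$$

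*Proof:* Condition (14) is clear. The field $z$ changes only near $x$, where it remains of size $O(1)N^{-1/2}$, so the point lies in $\mathcal W$. The logarithmic derivative of $Z$ in $t$ is $-t+\langle w_x+\partial_x\Psi+\partial_xV\rangle$. Now apply (15), Lemma 5b) and (7). ∎

If the field at $x$ is large, we freeze a corridor around it as well. For real $t$ put
$$\rho(t)=\min\{(4|t|/M)^{2/d},\,2R\}.$$
For $w\in\mathbb R^A$, let $X(w)$ be the smallest subset of $A$ which contains $x$ and, together with any site $y$, contains all $f\in A$ with $|f-y|<\rho(w_y)$. The condition $X(w)=X$ depends only on the restriction of $w$ to $X$. If $|w_x|\le M/4$, then $X(w)=\{x\}$.

Let $\mathcal L_X$ be the set of real $w$ supported in $X$ with $X(w)=X$ and $|w_x|>M/4$. For such $w$, the set $X$ is covered by the balls of radius $\rho(w_y)$ around the sites with $|w_y|>M/4$. Since $\rho(t)^d\le\min\{16t^2/M^2,\,8N^{2/3}\}$, we obtain

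$$|X|\le Cg(w)/M^2\qquad(w\in\mathcal L_X). \tag{16}$$

Call $y\in X$ *saturated* if $\rho(w_y)=2R$. Write $w=w'+w''$, where $w''$ is the part on the saturated sites. These sites are at distance at least $2R$ from $A\setminus X$. At the other sites of $X$,
$$|w_y|\le\tfrac M4\min\{\operatorname{dist}(y,A\setminus X),2R\}^{d/2}.$$
In particular $\|z(w')\|_\infty\le O(1)N^{-1/6}$. These bounds imply:

**(A)** Let $|t|\le2$. Let $v$ be supported within $2R_0$ of the saturated sites, with $\operatorname{Im}z(v)\le1/12$. Then $b+tw'+v$ is admissible for $A\setminus X$.

**Proposition 7:** If $w\in\mathcal L_X$ and $A\setminus X$ is regular, then
$$|Z(A\setminus X,b+w)|\le e^{-cg(w)}\,|Z(A\setminus X,b)|.$$

*Proof:* We omit $A\setminus X$ from the notation. Put $\zeta=z(w)$ and $s_k=2^{2^k}$. Then
$$\sum_{k\ge1}\#\{y:|\zeta_y|>s_k\}\log s_k\le\ell(\zeta).$$
So for any $k_0$ there is $s\in\{s_1,\dots,s_{k_0}\}$ such that $Y=\{y:|\zeta_y|>s\}$ satisfies

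$$|Y|\log s\le\ell(\zeta)/k_0. \tag{17}$$

We take $k_0$ large in terms of the constants in Lemmas 1 and 3. Thus $s\le C$. The set $Y$ lies within $R_0$ of the saturated sites.

Write $\zeta=\zeta^-+\zeta^+$, where $\zeta^+$ is the part on $Y$, and define $v$ by $z(v)=\zeta^-$. Then $\|v\|_\infty\le C\sqrt N$, and $v=w$ except within $R_0$ of $Y$. By (A), the points $b+tv$ for $0\le t\le1$, and $b+w$, are admissible.

We first pass from $b$ to $b+v$. Write the argument of the integrand in $Z(b+tv)$ as $\tilde w+tv$. Real translations preserve $\mathcal W$. So by (15), the expectation of a test function of $\tilde w$ is bounded by its norm $\|\cdot\|_b$. We have

$$\frac d{dt}\log Z(b+tv)=\zeta^-\cdot\nabla\Phi(t\zeta^-)+\sum_yv_y\langle\partial_y\Psi(\tilde w)\rangle+\langle\mathcal R\rangle+\langle\zeta^-\cdot\nabla_zV\rangle,$$

where $\mathcal R$ is the difference estimated in Lemma 2b). We bound the four terms.

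i) The first integrates to $\Phi(\zeta^-)$, whose real part is at most $-cN\ell(\zeta^-)$.

ii) On the support of $v$ the variable $\tilde w_y$ is frozen at $b_y$. This is zero for $y\in X$ and $O(1)$ otherwise. Lemma 5 applies at every site of $X$, and it bounds the second term by
$$\frac1M\sum_{y\in X}\min\{|w_y|,C\sqrt N\}+O(1)\sqrt N\,|Y|\le\frac{|X|+2g(w)}M+O(1)\sqrt N\,|Y|.$$

iii) By Lemmas 2b) and 5a), the third is at most $O(1)N^{2/3}\sum_y(\zeta_y^-)^2\le O(1)N^{2/3}\ell(\zeta)$.

iv) By (7), the last is at most $O(1)|X|/N$.

Next we pass from $b+v$ to $b+w$. The ratio $Z(b+w)/Z(b+v)$ is the expectation at $b+v$ of
$$\exp\big((\Phi+V)(z+\zeta^+)-(\Phi+V)(z)\big).$$
In this integral the $z_y$ with $y\in Y^+$ do not depend on the integration variables, and they are bounded by $2s$. Substituting these fixed values, we obtain a holomorphic function to which Lemma 3 applies on all of $\Omega$. By (15) and (7), the ratio has modulus at most
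$$\exp\big(-cN\ell(\zeta^+)+CN|Y|\log s\big).$$

Adding the contributions and using (17), we find
$$\log|Z(b+w)/Z(b)|\le-cN\ell(\zeta)+2g(w)/M+2|X|.$$
Lemma 4 and (16) complete the proof for large $M$. ∎

**Lemma 8:** Put $\sigma(w)=\max_y|w_y|$. For any fixed $c,C$, and for $M$ and then $N$ large,
$$\sum_X\int_{\mathcal L_X}C^{|X|}\sigma(w)^Ce^{-cg(w)}\,dw\le1/M.$$

*Proof:* By Bernoulli's inequality, $e^{\varepsilon g(w)}\ge\prod_y(1+\varepsilon w_y^2/k)^k$ whenever $\varepsilon N^{3/4}\ge k$. This has two consequences. First, $\sigma^C\le e^{cg/8}$ when $\sigma>M/4$. Second, the product probability measure $\nu$ on $\mathbb R^A$ with density proportional to $e^{-cg/4}$ has a bounded normalization per site.

By (16), all factors of the form $\text{const}^{|X|}$ together are at most $e^{cg/8}$. The sum is therefore bounded by $\sup e^{-cg/2}\sum_X\nu(X(w)=X)$. The events $X(w)=X$ are disjoint, and $g\ge M^2/32$ on each $\mathcal L_X$. ∎

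## 4 The Induction, Proof of the Absence of Ordering

### 4.1 Harnack's Inequality

Let $f$ be holomorphic with $\operatorname{Re}f\ge0$ on the unit polydisc of any dimension. Restrict $f$ to complex lines through the origin and use the Herglotz formula. For $r=\|p\|_\infty<1$ this gives

$$|f(p)-f(0)|\le\frac{2r}{1-r}\operatorname{Re}f(0),\qquad\operatorname{Re}f(0)\le\frac{1+r}{1-r}\operatorname{Re}f(p). \tag{18}$$

Hence, if $\|p\|_\infty,\|p'\|_\infty\le1-\delta$,

$$|f(p)-f(p')|\le8\delta^{-2}\operatorname{Re}f(p'). \tag{19}$$

To apply this to a large field, we place it in a polydisc of admissible points.

**Lemma 9:** Let $b$ be admissible for $A$, let $w\in\mathcal L_X$, and write $\sigma=\sigma(w)$. There is a family of points $b+v$, all admissible for $A\setminus X$, which is parametrized affinely by the unit polydisc and has the following properties.

a) The parameters of $v=0$ and of $v=w$ have norm at most $1-c\sigma^{-2}$.

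b) $\|v\|_\infty\le\sigma^4$, and $v$ is supported in the union of $X$ and the $2R_0$-neighbourhood of the saturated sites.

c) This union lies within distance $2|X|\sigma$ of $x$.

*Proof:* Take $v=tw'+\sqrt N\,T^{-1}\xi$ with $|t|<2$. Here $\xi$ is supported within $R_0$ of the saturated sites. Each of its entries there ranges over the disc with centre $-12i\sigma^2$ and radius $12\sigma^2+1/12$. Admissibility follows from (A).

The two points in a) are $(t,\xi)=(0,0)$ and $(1,z(w''))$. Their $\xi$-entries are real and bounded by $\sigma$, so they lie within $12\sigma^2+1/24$ of the centre. This proves a).

If a saturated site exists, then $\sigma\ge MN^{1/3}/4$. This gives b) and also $2R_0\le\sigma$. Part c) follows because $\rho(w_y)\le\sigma$ for all $y$. ∎

### 4.2 The Induction on the Volume

**Proposition 10:** For $M$ large and $N\ge N_0$, every $A\subset\Lambda$ is regular.

*Proof:* We prove a stronger statement by induction on $|A|$. Let $b$ and $b^*$ be admissible for $A$, and let $a_f\ge0$. Let $F$ be a test function with

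$$\operatorname{Re}F\ge-h\ \text{ on }\mathcal W,\qquad h(w)=\sum_fa_f|w_f-b_f^*|^2.$$

Put

$$\varepsilon_y=M^2\sum_fa_f(1+|y-f|)^{-d-1},\qquad \mathcal P(A,b)=\operatorname{Re}\langle F\rangle_{A,b}+h(b)+\sum_{y\in A}\varepsilon_y.$$

The claim is that $Z(A,b)\ne0$ and $\mathcal P(A,b)\ge0$, and that for all $x\in A$

$$|Z(A,b)|\ge\tfrac12|Z(A\setminus x,b)|, \tag{20}$$

$$|\langle F\rangle_{A,b}-\langle F\rangle_{A\setminus x,b}|\le\tfrac12\mathcal P(A\setminus x,b)+\varepsilon_x. \tag{21}$$

Regularity follows from $\mathcal P\ge0$, applied with $b^*=b$ to the functions $\alpha+e^{i\vartheta}F$. The claim is obvious for $A=\emptyset$. Moreover (21) implies

$$\mathcal P(A,b)\ge\tfrac12\mathcal P(A\setminus x,b). \tag{22}$$

So it suffices to prove (20) and (21), assuming the claim for all proper subsets of $A$.

Let $Z_0$, $F_0$ and $\mathcal P_0$ be the values of $Z$, $\langle F\rangle$ and $\mathcal P$ at $(A\setminus x,b)$. Decomposing (13) according to $X(w)$ gives

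$$\begin{aligned}Z(A,b)\langle F\rangle_{A,b}={}&\int_{-M/4}^{M/4}Z(A\setminus x,b+t\delta_x)\,\langle F\rangle_{A\setminus x,\,b+t\delta_x}\frac{dt}{\sqrt{2\pi}}\\&+\sum_X\int_{\mathcal L_X}Z(A\setminus X,b+w)\,\langle F\rangle_{A\setminus X,\,b+w}\frac{dw}{(2\pi)^{|X|/2}}.\end{aligned} \tag{23}$$

First take $F=1$ and divide by $Z_0$. By Proposition 6 we have $|u(t)|\le1/4$, so the first term has real part at least $0.7$. By Proposition 7 and repeated use of (20),

$$|Z(A\setminus X,b+w)|\le2^{|X|}e^{-cg(w)}|Z_0|. \tag{24}$$

So the second term is at most $1/M$ by Lemma 8. This proves (20).

Now apply (23) to $F-F_0$. We begin with the small field term. For $|t|<M$ we have $h(b+t\delta_x)\le h(b)+\varepsilon_x$. By the induction hypothesis, the holomorphic function
$$t\mapsto\langle F\rangle_{A\setminus x,\,b+t\delta_x}+h(b)+\sum_{y\in A}\varepsilon_y$$
has nonnegative real part on this disc. For $|t|\le M/4$, (18) gives
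$$|\langle F\rangle_{A\setminus x,\,b+t\delta_x}-F_0|\le\frac{3|t|}M(\mathcal P_0+\varepsilon_x).$$
The small field term is therefore at most $(4/M)|Z_0|(\mathcal P_0+\varepsilon_x)$.

For a large field term, remove the sites of $X\setminus x$ one after another. By (21) and (22),

$$\mathcal P(A\setminus X,b)\le2^{|X|}\mathcal P_0,\qquad|\langle F\rangle_{A\setminus X,b}-F_0|\le2^{|X|}\mathcal P_0+\sum_{y\in X}\varepsilon_y. \tag{25}$$

Consider the family $b+v$ of Lemma 9. On the support of $v$ we have $|b_f-b_f^*|\le\sigma$. Indeed the difference vanishes on $X$, and it is $O(1)$ near the saturated sites. By Lemma 9c), both $a_f$ and $\varepsilon_f$ are at most $(3|X|\sigma)^{d+1}\varepsilon_x$ on this support. Hence, throughout the family,
$$h(b+v)\le h(b)+\eta,\qquad\sum_{y\in X}\varepsilon_y\le\eta,\qquad\text{where }\eta=C^{|X|}\sigma^C\varepsilon_x.$$
By the induction hypothesis,
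$$\langle F\rangle_{A\setminus X,\,b+v}+h(b)+\eta+\sum_{y\in A\setminus X}\varepsilon_y$$
has nonnegative real part on the polydisc. So (19) gives
$$|\langle F\rangle_{A\setminus X,\,b+w}-\langle F\rangle_{A\setminus X,b}|\le C\sigma^4\big(\mathcal P(A\setminus X,b)+\eta\big).$$
Together with (25), this yields
$$|\langle F\rangle_{A\setminus X,\,b+w}-F_0|\le C^{|X|}\sigma^C(\mathcal P_0+\varepsilon_x).$$
By (24) and Lemma 8, the large field terms add up to at most $M^{-1}|Z_0|(\mathcal P_0+\varepsilon_x)$.

Dividing by $|Z(A,b)|\ge|Z_0|/2$, we bound the left side of (21) by $(10/M)(\mathcal P_0+\varepsilon_x)$. This proves (21). ∎

### 4.3 The Thermodynamic Limit and the Correlation Functions

We now fix $M$, so that all constants depend on $d$ only. A local polynomial is a polynomial in the components of finitely many spins. We write $\tau_n$, $n\in\mathbb Z^d$, for the lattice translations.

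**Theorem:** On the pyrochlore and the kagome lattice there are constants $N_0,C,c$ such that the following holds for all $N\ge N_0$ and all $0\le\beta<\infty$.

a) The Gibbs measures on the tori converge as $L\to\infty$ to a state $\langle\cdot\rangle_\beta$. The free energy per site and the expectations of all local polynomials are real analytic in $\beta\in[0,\infty)$.

b) For every local polynomial $F$ there is a constant $C_{F,N}$, independent of $\beta$, such that for all finitely supported sequences $(c_n)$
$$\Big\langle\Big|\sum_nc_n\big(\tau_nF-\langle F\rangle_\beta\big)\Big|^2\Big\rangle_\beta\le C_{F,N}\sum_n|c_n|^2.$$

c) The covariance $\Gamma_{xy}=\langle S^1_xS^1_y\rangle_\beta$ satisfies $|\Gamma_{xy}|\le Ce^{-c|x-y|/\sqrt{1+\beta}}$.

d) The bounds (3) hold, with $G$ defined by (2) on the infinite lattice.

e) Every periodic Gibbs state has $\langle S_x^aS_y^{a'}\rangle=\delta_{aa'}\Gamma_{xy}$ and $\langle S_x\rangle=0$.

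*Remarks:* Taking $c_n=e^{iq\cdot n}$ on a large box in b) shows that no local polynomial has a Bragg peak at any momentum. Its structure factor does not even diverge as $\beta\to\infty$. In e), periodic means invariant under a group of translations of finite index. We do not claim uniqueness among all Gibbs states.

*Proof:* We work on a torus satisfying (4). Proposition 10 with $A=\Lambda$ and $b=0$, together with (8), shows that the partition function does not vanish for any source satisfying (6). It also shows that the expectation of a local polynomial is holomorphic in $J$, with

$$|\langle F\rangle_J|\le\sup_\Omega|\hat F|\le C_F. \tag{26}$$

a) A complex inverse temperature $\beta'$ corresponds to $J=(\beta'-\beta)B^tB$. This satisfies (6) when $|\beta'-\beta|\le cN^{-2}$. So for large $L$ the expectations are holomorphic and uniformly bounded in a complex neighbourhood of any given interval $[0,\beta_1]$. They converge for small real $\beta$, by Dobrushin's uniqueness theorem [19]. By Vitali's theorem they converge on the whole neighbourhood, to a holomorphic limit. The free energy is obtained by integrating the energy per site. It now suffices to prove b), c) and d) on the tori.

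b) We may assume that $F$ is a monomial. Suppose first that its degree is odd, so that $\langle F\rangle=0$. Every Wick pairing of $\tau_nF\,\tau_mF$ has at least one line between the two factors. As a matrix in $(n,m)$ it is therefore an entrywise product of submatrices of $G(z)$, multiplied on both sides by bounded diagonal matrices. Its operator norm is bounded uniformly on $\Omega$, and (15) gives the claim.

If the degree is even, write $F=O_1\cdots O_k$ with quadratic monomials $O_j$. Add $\sum_{n,j}t_{n,j}\tau_nO_j$ to the exponent, with $|t_{n,j}|<r=cN^{-2}/k$. By (26), $f(t)=\langle F\rangle_t$ is bounded on this polydisc. For nonempty $I\subset\{1,\dots,k\}$ we claim that

$$\sum_n\Big|\Big(\prod_{j\in I}\frac\partial{\partial t_{n,j}}\Big)f(0)\Big|\le r^{-|I|}\sup|f|. \tag{27}$$

To see this, set the variables with $j\notin I$ to zero. Average over the rotations of the remaining variables which fix all the products $p_n=\prod_{j\in I}t_{n,j}$. The result is a bounded holomorphic function of the $p_n$. Cauchy's estimate on a line $p_n=pe^{i\vartheta_n}$, with suitable phases, gives (27).

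By the Leibniz rule, the covariance of $F$ and $\tau_nF$ is the sum over $I$ of these derivatives, multiplied by $\langle\prod_{j\notin I}O_j\rangle$. So it is absolutely summable in $n$, uniformly in $\beta$. This implies b).

c) Let $\psi(x)=\mu|x-y|$ with $0<\mu\le1$. For $u\in\mathbb C^\Lambda$, expanding $e^{\pm\psi}$ on each simplex gives
$$\operatorname{Re}\big(\overline{Be^{\psi}u}\cdot Be^{-\psi}u\big)\ge\|Bu\|^2-C\mu\|Bu\|\|u\|-C\mu^2\|u\|^2\ge-C\mu^2\|u\|^2.$$
For $\mu=c(1+\beta)^{-1/2}$ the matrix $e^\psi(Q+iz)e^{-\psi}$ therefore has real part at least $1/12$. Thus $|G(z)_{xy}|\le12e^{-\mu|x-y|}$ on $\Omega$, and (26) applies.

d) Take $J=0$. By G1, the expectation $m$ of $z_y$ does not depend on $y$. By (12), the function $|z_y|^2$ has norm $\|\cdot\|_0$ at most $C/N$. The expansion
$$G(z)=G-iGzG-GzG(z)zG$$
and (15) now give, for real $u$,
$$\big|u\cdot(\Gamma-G)u+im\|Gu\|^2\big|\le(C/N)\|Gu\|^2.$$
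For $u=\delta_y$ the first term vanishes, because $\Gamma_{yy}=G_{yy}=1$. Hence $|m|\le C/N$. Since $\|Gu\|^2\le3\,u\cdot Gu$, we obtain (3). At fixed $\beta$, the torus values of $\lambda$ and $G$ converge to those of the infinite lattice.

e) Add to the exponent $t$ times the sum of the translates of $S_x^aS_y^{a'}$ under the group in question, on tori compatible with that group. By (26), the $t$-derivatives of the finite volume pressures are holomorphic and uniformly bounded near $t=0$. So the limiting pressure is differentiable at $t=0$, and its derivative is given by the expectation in $\langle\cdot\rangle_\beta$. Every invariant Gibbs state is a tangent functional to the pressure [19], so it has the same expectation. Finally, c) shows that the spatial averages of $S$ over each orbit of the group tend to zero in mean square. Hence $\langle S_x\rangle=0$. ∎

It remains to describe the state at zero temperature. For $q\ne0$, let $P(q)$ be the orthogonal projection of $\mathbb C^{d+1}$ onto
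$$\Big\{m:\ \sum_{j=0}^dm_j=\sum_{j=0}^de^{iq_j}m_j=0\Big\},\qquad q_0=0.$$
This is the symbol of the projection onto $\ker B$.

**Corollary:** Let $N\ge N_0$. Every limit point of $\langle\cdot\rangle_\beta$ as $\beta\to\infty$ is supported on ground states and satisfies b). Its structure factor satisfies, for almost every $q$,

$$\Big(1-\frac CN\Big)\frac{d+1}{d-1}P(q)\le\hat\Gamma(q)\le\Big(1+\frac CN\Big)\frac{d+1}{d-1}P(q). \tag{28}$$

In particular $\hat\Gamma$ is bounded but discontinuous at $q=0$, and $\sum_y|\Gamma_{xy}|=\infty$.

*Proof:* As $\beta\to\infty$ we have $\lambda\to(d-1)/(d+1)$, and the symbol of $G$ converges boundedly to $\frac{d+1}{d-1}P(q)$ for $q\ne0$. The bounds b) and d) pass to the limit, which gives (28). It follows that $B\Gamma B^t=0$, so $BS=0$ almost surely.

Along the ray $tq$, as $t\to0$, the range of $P$ tends to $\{m:\sum_jm_j=\sum_jq_jm_j=0\}$. This space depends on the direction of $q$. We may assume $N_0>C$, and then no function continuous at the origin can satisfy (28). ∎

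Thus the limit states have the pinch points of a Coulomb phase. The exact asymptotic form of $\Gamma_{xy}$ at large distance predicted in [5] is a finer statement, which we have not proved.
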